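# The homological bound for entropy is sharp on simply connected manifolds of dimension at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $s(f)$ be the spectral radius of the action of a diffeomorphism $f$ on homology. Every smooth diffeomorphism isotopic to $f$ has entropy at least $\log s(f)$. Shub asked whether, on a simply connected manifold, structurally stable diffeomorphisms isotopic to $f$ come arbitrarily close to this bound. We prove that they do in every dimension other than four. In dimension at least five and for $s(f)>1$, we find all the entropies of Smale diffeomorphisms in the isotopy class, and in particular decide when they attain the bound.

## Introduction

### A. Entropy in an isotopy class

Let $f$ be a diffeomorphism of a closed manifold $M$. Write $h(f)$ for its topological entropy and $s(f)$ for the spectral radius of $f_*$ on $H_*(M;\mathbf R)$. A *Smale diffeomorphism* satisfies Axiom A and strong transversality and has a zero-dimensional nonwandering set. Such a map is structurally stable.

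Smale [17] found one in every isotopy class. Shub and Sullivan [15] described its dynamics by the matrices of a chain map representing $f_*$. This started the search for the simplest map in a given class [13]. The inequality
$$h(f)\geq\log s(f)$$
was proved by Bowen [1] for Smale diffeomorphisms, by Shub and Williams [16] under Axiom A and the no-cycle condition, and by Yomdin [19] for all $C^\infty$ maps.

The fundamental group can force more entropy, as pseudo-Anosov classes acting trivially on homology show. Even for simply connected $M$, Smale diffeomorphisms need not attain the bound. For $s(f)=1$ and $\dim M\geq6$, Shub and Sullivan [15] and Franks and Shub [5] identified the obstruction to entropy zero, which lies in a group shown to be nonzero by Lenstra [8]. Maller and Shub [10] studied further which matrices occur. What remained was the following question, which Shub poses in [14].

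*Let $M$ be simply connected. Does the isotopy class of $f$ contain diffeomorphisms $f_j$, satisfying Axiom A and strong transversality, with $h(f_j)\to\log s(f)$?*

We know of no earlier solution. The difficulty is that the entropy is computed from the absolute values of the matrix entries, so cancellation between signs is lost. Replacing $f$ by a high power recovers the cancellation, but changes the isotopy class.

Our use of convergent series echoes Pajitnov's proof [12] that Novikov's incidence coefficients are generically rational. He splices a Morse flow of a level set into the gradient descent. The descent then respects a handle filtration and is recorded by a finite integer matrix $H$. The series counting trajectories have denominator $\det(1-tH)$, and hence converge in a disc. For a fibration over the circle the descent is a diffeomorphism, and the splicing is the earlier isotopy of [17] and [15].

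We go in the opposite direction: we first change the denominator, inside a ring of convergent integer series, and then build the dynamics. Multiplication by binomials $1\pm t^k$, which correspond to periodic orbits and carry no entropy, brings the denominator so close to $1$ that its signs no longer matter.

### B. Statement of the main theorem

A *Perron number* is a real algebraic integer $\geq1$ which exceeds the moduli of its other conjugates. A *weak Perron number* is a positive root of a Perron number. These are dense in $[1,\infty)$.

Put $s=s(f)$. Let $\Lambda_k$ be the list, with multiplicities, of the eigenvalues of modulus $s$ of $f_*$ on $H_k(M;\mathbf C)$. Set
$$r_j=\sum_k(-1)^k\sum_{\lambda\in\Lambda_k}(\lambda/s)^j,\qquad j\geq1 .$$

**Main Theorem.** *Let $M$ be a closed simply connected manifold of dimension $n\geq5$, and let $f$ be a diffeomorphism of $M$.*

1. *For every weak Perron number $\kappa>s$, the map $f$ is isotopic to a Smale diffeomorphism of entropy $\log\kappa$.*
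2. *Suppose that $s>1$. Then $f$ is isotopic to a Smale diffeomorphism of entropy $\log s$ if and only if the following two conditions hold:*
   - (P1) *$\lambda/s$ is a root of unity for all $k$ and all $\lambda\in\Lambda_k$;*
   - (P2) *all the numbers $r_j$ are rational.*

The entropy of a Smale diffeomorphism is always the logarithm of a weak Perron number. So for $s>1$ the theorem lists all the values that occur.

**Corollary.** *If $M$ is closed and simply connected and $\dim M\neq4$, the infimum of the entropy over the Smale diffeomorphisms isotopic to $f$ equals $\log s(f)$. So does the infimum over all smooth diffeomorphisms isotopic to $f$.*

For $n\geq5$ this follows from (1) and Yomdin's theorem. For $n=2,3$ the manifold is a sphere (by Perelman's theorem if $n=3$), and $f$ is isotopic to the identity or to a reflection (by [3] if $n=3$). Both classes contain north-south maps.

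### C. Cases left open

The proof uses the Whitney trick and says nothing in dimension four. We also do not decide whether the infimum is always attained by some smooth diffeomorphism that is not required to be hyperbolic. By (2), it is attained when $n\geq5$, $s>1$ and the eigenvalues of modulus $s$ are real.

### D. Remarks on the contents and the sources

§§1 and 2 reduce the problem to algebra. For $n\geq6$ this reduction is essentially that of [15]. We give a proof that includes $n=5$. §3 contains the construction with binomials. §4 passes from polynomials to chain complexes and proves the Main Theorem. §5 is independent of the rest and is needed only for (2).

The expansion into powers of $1-t^k$ used in §3 was applied to nonnegative matrices by Kim, Ormes and Roush [7]. The group in §4 is an analogue of the obstruction group of [5], and Lemma 4.3 is the usual cofinality argument of $K$-theory (compare [18]). The argument of §5 is Lind's [9].

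### E. Remarks on the terminology

Manifolds and maps are $C^\infty$, and from now on $M$ is as in the Main Theorem. For a matrix $A$, the matrix of absolute values of its entries is $|A|$, and its spectral radius is $\rho(A)$.

Put $R=\mathbf Z[t]$. A *module* is an $R$-module that is finitely generated as an abelian group. A *lattice* is a module that is free as an abelian group. The eigenvalues and the characteristic polynomial of a module $H$ are those of $t$ on $H\otimes\mathbf Q$.

A *complex* is a chain complex of finitely generated free abelian groups that vanishes outside the degrees $2,\dots,n-2$. It is *elementary* if it is a direct sum of complexes $\mathbf Z\xrightarrow{\,1\,}\mathbf Z$. A *pair* $(C,F)$ is a complex with a chain endomorphism. Letting $t$ act as $F$ makes each $C_k$ a lattice. Two pairs are *equivalent* if there is a chain homotopy equivalence $\theta:C'\to C$ with $\theta F'\simeq F\theta$.

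## §1. Preliminaries on Morse functions and cellular diffeomorphisms

### A. Morse data

**Definition 1.1.** A *Morse datum* is a Morse function $\phi$ on $M$ with a gradient-like field $v$, such that:

- $\phi=k$ at the critical points of index $k$;
- there is exactly one critical point of index $0$ and one of index $n$;
- there are no critical points of index $1$ or $n-1$. △

Morse data exist by [11, Theorems 4.8 and 8.1], applied to the complement of two discs.

Put $M_k=\{\phi\leq k+1/2\}$, and let $\Phi_T$ be the flow of $-v$. For a critical point $x$ of index $k$, let $D(x)$ and $D^*(x)$ be its descending and ascending discs in $\{|\phi-k|\leq1/2\}$. Their dimensions are $k$ and $n-k$.

Let $A_k$ be the union of the full descending manifolds of the critical points of index $\leq k$. Let $B_k$ be the union of the full ascending manifolds of the critical points of index $>k$. Then
$$A_k=\bigcap_{T\geq0}\Phi_T(M_k),\qquad M\setminus B_k=\bigcup_{T\geq0}\Phi_{-T}(\operatorname{Int}M_k).\tag{1.1}$$

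### B. Inserting the Morse flow

A diffeomorphism $g$ is *cellular* if $g(M_k)\subset\operatorname{Int}M_k$ for all $k$.

**Lemma 1.2.** *If $g(A_k)\cap B_k=\emptyset$ for all $k$, then $\Phi_Tg\Phi_T$ is cellular for large $T$. Every diffeomorphism is isotopic to a cellular one.*

*Proof.* By the first formula in (1.1), the compact set $g\Phi_{T_0}(M_k)$ misses $B_k$ for some $T_0$. By the second, $\Phi_T$ takes it into $\operatorname{Int}M_k$ for large $T$. Since $\Phi_T(M_k)\subset\Phi_{T_0}(M_k)$ for $T\geq T_0$, the first assertion follows.

The sets $A_k$ and $B_k$ are finite unions of submanifolds of dimensions at most $k$ and $n-k-1$. So a generic perturbation of any diffeomorphism satisfies the hypothesis. □

### C. The chain map

The groups $C_k=H_k(M_k,M_{k-1})$ have the bases $[D(x)]$ and form the cellular chain complex of $M$. The degrees $0$ and $n$ split off, and we write $C$ for the remaining complex.

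A cellular $g$ induces a chain map $F(g)$ on $C$. Its entries are the intersection indices of $g(D(x))$ with $D^*(y)$. As for CW complexes, homotopic filtration-preserving maps induce chain homotopic maps.

We need one explicit case. Let $g_\tau$, $0\leq\tau\leq1$, join two cellular diffeomorphisms. Suppose that $g_\tau(M_j)\subset M_j$ for $j\neq k$ and that $g_\tau(M_k)\subset M_{k+1}$. Filtering $M\times[0,1]$ by the sets $M_j\times\{0,1\}\cup M_{j-1}\times[0,1]$ gives
$$F(g_1)-F(g_0)=\partial\Delta+\Delta\partial.\tag{1.2}$$
Here $\Delta$ has only one component, $C_k\to C_{k+1}$. Its entries are the intersection indices of the suitably oriented tracks $D(x)\times[0,1]\to M$ with the discs $D^*(y)$.

### D. Fitting

**Theorem 1.3** (Smale [17], Shub and Sullivan [15]; see also [4]). *Let $g$ be cellular, and let $g(D(x))$ be transverse to $D^*(y)$ whenever $x$ and $y$ have the same index. For index $k$, let $G_k$ be the matrix of the numbers of intersection points of these discs. Then $g$ is isotopic to a Smale diffeomorphism whose nonwandering dynamics is that of the subshifts of finite type defined by the $G_k$. Its entropy is $\log\max_k\rho(G_k)$.*

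For a Morse datum we have $G_0=G_n=(1)$.

## §2. Realization of pairs

**Theorem 2.1.** *Let $f$ be cellular. Let $(C',F')$ be a pair equivalent to $(C,F(f))$, with chosen bases of the groups $C'_k$. Then $f$ is isotopic to a Smale diffeomorphism of entropy*
$$\log\max\bigl(1,\ \max_k\rho(|F'_k|)\bigr).$$

The proof follows three lemmas.

### A. Stabilization

**Lemma 2.2.** *If $(C',F')$ and $(C,F)$ are equivalent, there are elementary complexes $E',E$ and an isomorphism $C'\oplus E'\cong C\oplus E$ that takes $F'\oplus0$ to a map homotopic to $F\oplus0$.*

*Proof.* Let $\theta:C'\to C$ be the equivalence. Let $E'$ be the sum, over $3\leq k\leq n-2$, of the complexes $C_k\xrightarrow{\,1\,}C_k$ placed in degrees $k,k-1$. Map each summand to $C$ by $(\mathrm{id},\partial)$.

Together with $\theta$, this gives a homotopy equivalence $\tilde\theta:C'\oplus E'\to C$. It is onto in degrees $\geq3$. It is also onto in degree $2$, since there its image contains the boundaries and maps onto $H_2$.

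The kernel $E$ is free and acyclic, hence elementary. As $E$ is contractible, $\tilde\theta$ splits as a map of complexes. Finally, $\tilde\theta(F'\oplus0)\simeq F\tilde\theta$. □

### B. Chain homotopies

**Lemma 2.3.** *Let $g$ be cellular. Every chain map homotopic to $F(g)$ equals $F(g')$ for some cellular $g'$ isotopic to $g$.*

*Proof.* It suffices to add $\partial\Delta+\Delta\partial$ when $\Delta$ has a single nonzero entry $\pm1$. Let this entry correspond to points $x,y$ of indices $k,k+1$, where $2\leq k\leq n-3$.

The set $\Omega=\operatorname{Int}M_{k+1}\setminus g(M_{k-1})$ is connected, because $M_{k+1}$ is recovered from its closure by attaching handles of index $\geq n-k+1$. Join $g(D(x))$ to $D^*(y)$ by an embedded arc in $\Omega$. Choose its interior to miss all the $g$-images of descending discs of index $k$ and all the ascending discs of index $k+1$. This is possible because these discs have codimension at least $3$.

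Near the arc choose coordinates $(z_0,z_1,z_2)\in\mathbf R\times\mathbf R^k\times\mathbf R^{n-k-1}$ in which the arc is $[0,1]\times0\times0$ and
$$g(D(x))=\{z_0=0,\ z_2=0\},\qquad D^*(y)=\{z_0=1,\ z_1=0\}.$$
Let $\psi_\tau$ be an isotopy, supported near the arc, that pushes the first disc in the $z_0$-direction past the second. The track crosses $D^*(y)$ once, transversely. The crossing can be given either sign, since the space of oriented $k$-planes in $\mathbf R^{n-1}$ is connected.

The maps $\psi_\tau g$ send $M_j$ into $\operatorname{Int}M_j$ for $j\neq k$. Moreover, $\psi_1g(A_k)$ misses $B_k$. By Lemma 1.2, $g'=\Phi_T\psi_1g\Phi_T$ is cellular for large $T$.

Join $g$ to $g'$ first through the maps $\psi_\tau g$ and then through the maps $\Phi_\tau\psi_1g\Phi_\tau$. The second stage creates no crossings, because the flow preserves $A_k$ and $B_k$. Now apply (1.2). □

### C. Removing superfluous intersections

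**Lemma 2.4.** *Every cellular $g$ is isotopic, through cellular maps, to one that satisfies the hypothesis of Theorem 1.3 with $G_k=|F(g)_k|$ for $2\leq k\leq n-2$.*

*Proof.* A small perturbation gives transversality. Fix $k$ and put $\Omega=\operatorname{Int}M_k\setminus g(M_{k-1})$. Let $X$ and $Y$ be the intersections with $\Omega$ of $\bigcup g(D(x))$ and $\bigcup D^*(y)$, where $x$ and $y$ have index $k$.

Composing $g$ with an isotopy supported in $\Omega$ keeps it cellular. It also leaves the intersections of every other index $j$ unchanged. Indeed, for $j<k$ the images of the descending discs lie in $g(M_{k-1})$, and for $j>k$ the ascending discs lie outside $M_k$.

The manifold $M_k$ is simply connected, and it is recovered from $\overline\Omega$ by attaching handles of index $\geq n-k+1\geq3$. Hence $\Omega$ is simply connected.

By Whitney's theorem [11, Theorem 6.6], in a simply connected manifold of dimension at least five, two intersection points of opposite signs on the same components of $X$ and $Y$ can be removed. If one of the two submanifolds has codimension two, the theorem requires in addition that the fundamental group of its complement inject into that of $\Omega$. There are two such cases.

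- If $k=2$, the flow shows that $\Omega\setminus Y$ is homotopy equivalent to $M_1\setminus g(M_1)$.
- If $k=n-2$, the flow shows that $\Omega\setminus X$ is homotopy equivalent to $M_k\setminus g(M_k)$.

Both $M_1$ and the closure of $M\setminus M_{n-2}$ are balls. So in each case the space is a ball with a smaller ball removed, and it is simply connected. We can therefore cancel all pairs of opposite signs, for one $k$ after another. □

### D. Proof of Theorem 2.1

Take $E,E'$ from Lemma 2.2. For each summand $\mathbf Z\to\mathbf Z$ of $E$, in degrees $k+1,k$, create a cancelling pair of critical points in a collar above $\partial M_k$. This enlarges $M_k$ by a trivial $k$-handle and leaves the other terms of the filtration unchanged.

The identity of $M$ induces an injection of the old complex into the new one, with cokernel $\mathbf Z\xrightarrow{\,1\,}\mathbf Z$. This injection splits. We thus obtain a Morse datum with complex $C\oplus E$. By Lemma 1.2, $f$ is isotopic to a map that is cellular for this datum, and by §1.C its chain map is homotopic to $F(f)\oplus0$.

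Identify $C\oplus E$ with $C'\oplus E'$, and extend the chosen bases of $C'$ by bases of $E'$. By the basis theorem [11, Theorem 7.6], which applies to the indices $2,\dots,n-2$, these bases are given by the descending discs of a Morse datum with the same sets $M_k$.

Lemma 2.3 now gives a cellular map with chain map exactly $F'\oplus0$. Lemma 2.4 and Theorem 1.3 finish the proof. □

## §3. The binomial construction

Fix a real number $\mu>1$. For a power series put
$$\Bigl\|\sum c_kt^k\Bigr\|=\sum|c_k|\,\mu^{-k}.$$
The real series of finite norm form a Banach algebra.

### A. Multiplying by binomials

A *binomial product* is a finite product of polynomials $1\pm t^k$ with $k\geq1$.

**Theorem 3.1.** *Let $a\in\mathbf Z[t]$ and $a(0)=1$.*

1. *For every $K$ there is a binomial product $q$ with $aq\equiv1\pmod{t^{K+1}}$.*
2. *If $a$ has no zeros in the disc $|t|\leq1/\mu$, there is a binomial product $q$ with $\|aq-1\|<1$.*

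*Proof.* Matching coefficients one degree at a time gives integers $e_k$ with
$$a=\prod_{k\geq1}(1-t^k)^{e_k}\quad\text{in }\mathbf Z[[t]].$$
For positive integers $K$ and $j$ put
$$q=\prod_{k\leq K,\ e_k<0}(1-t^k)^{-e_k}\ \cdot\prod_{k\leq K,\ e_k>0}\ \prod_{i=0}^{j-1}\bigl(1+t^{2^ik}\bigr)^{e_k}.$$
Since $(1-t^k)\prod_{i<j}(1+t^{2^ik})=1-t^{2^jk}$, we get
$$aq=\prod_{k>K}(1-t^k)^{e_k}\ \cdot\prod_{k\leq K,\ e_k>0}\bigl(1-t^{2^jk}\bigr)^{e_k}.\tag{3.1}$$
Taking $2^j>K$ proves (1).

For (2), write $a=\prod_{i=1}^d(1-\lambda_it)$ and put $\nu=\max(1,|\lambda_1|,\dots,|\lambda_d|)$. Then $\nu<\mu$. Logarithmic differentiation gives
$$\sum_{k\mid m}ke_k=\sum_i\lambda_i^m .$$
By Möbius inversion, $|e_k|\leq d\nu^k$. Therefore
$$\sum_{k>K}|e_k|\,\|\log(1-t^k)\|\ \leq\ \frac d{1-\mu^{-1}}\sum_{k>K}(\nu/\mu)^k,$$
which tends to $0$ as $K\to\infty$.

So the first factor in (3.1) tends to $1$ in norm. Fix $K$ for which its distance from $1$ is less than $1/2$. For this $K$, the second factor tends to $1$ as $j\to\infty$. □

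### B. Tame lattices

**Definition 3.2.** A lattice is *tame* if in some basis the matrix $A$ of $t$ satisfies $\rho(|A|)\leq\mu$. The zero lattice counts as tame. △

For $a\in\mathbf Z[t]$ of degree $d$ with $a(0)=1$, put $a^*(t)=t^da(1/t)$. This polynomial is monic, and $(ab)^*=a^*b^*$. The dual of a lattice $L$ is $L^\vee=\operatorname{Hom}(L,\mathbf Z)$, with $t$ acting by transposition.

**Lemma 3.3.** *Duals and extensions of tame lattices are tame. The lattice $R/(t)$ is tame. The lattice $R/(a^*)$ is tame if $a$ is a binomial product, or if $a(0)=1$ and $\|a-1\|<1$.*

*Proof.* A dual has the transposed matrix, and an extension has a block triangular matrix. On $R/(t)$ the matrix is zero. On $R/(t^k\pm1)$ it is a signed permutation matrix, and binomial products give iterated extensions of these lattices.

Finally, let $a=1+\sum_{k=1}^dc_kt^k$ with $\|a-1\|<1$, and let $A$ be the companion matrix of $a^*$. Then $|A|$ is the companion matrix of $t^d-\sum|c_k|t^{d-k}$. This polynomial has no root $z$ with $|z|\geq\mu$, since $\sum|c_k||z|^{-k}<1$ for such $z$. □

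## §4. Summands of tame lattices and proof of the Main Theorem

### A. The group $W$

**Lemma 4.1.** *If $L$ and $L^\vee$ are quotients of tame lattices, then $L$ is a direct summand of a tame lattice.*

*Proof.* There are tame lattices $N,N'$ and $R$-linear maps $\alpha:N\to L$ and $\beta:L\to N'$, such that $\alpha$ is onto and $\beta$ is split injective over $\mathbf Z$. The map $\beta$ is the dual of a surjection onto $L^\vee$.

Choose $\mathbf Z$-linear maps $\sigma:L\to N$ and $r:N'\to L$ with $\alpha\sigma=1$ and $r\beta=1$. Put $\gamma=(\sigma t-t\sigma)r$. Make the group $N\oplus N'$ a lattice by
$$t(x,y)=(tx+\gamma y,\ ty).$$
It is an extension of $N'$ by $N$, so it is tame.

We have $\gamma\beta=\sigma t-t\sigma$ and $\alpha\gamma=0$. Hence the maps $l\mapsto(\sigma l,\beta l)$ and $(x,y)\mapsto\alpha x$ are $R$-linear. Their composition is the identity of $L$. □

**Definition 4.2.** Let $\mathcal S$ be the class of direct summands of tame lattices. Identify $L,L'\in\mathcal S$ if $L\oplus N\cong L'\oplus N'$ for some tame $N,N'$. The resulting classes $[L]$ form an abelian group $W$ under direct sum. △

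Inverses exist by the definition of $\mathcal S$. Note that $[L]=0$ exactly when $L\oplus N$ is tame for some tame $N$.

**Lemma 4.3.** *If $0\to L_1\to L\to L_2\to0$ is exact and $L_1,L_2\in\mathcal S$, then $L\in\mathcal S$ and $[L]=[L_1]+[L_2]$.*

*Proof.* Choose $L_i'$ with $L_i\oplus L_i'$ tame. Then $L\oplus L_1'\oplus L_2'$ is an extension of tame lattices, and so it is tame. □

### B. Admissible modules

A monic irreducible $p\in R$ is *admissible* if $R/(p)$ is a quotient of a tame lattice. A module is *admissible* if all irreducible factors of its characteristic polynomial are admissible. Submodules, quotients and extensions of admissible modules are admissible, and so are all finite modules.

**Lemma 4.4.**

1. *Every admissible lattice belongs to $\mathcal S$.*
2. *If all roots of a monic irreducible $p$ have modulus less than $\mu$, then $p$ is admissible and $[R/(p)]=0$.*
3. *Every admissible module is a quotient of an admissible lattice.*

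*Proof.* (1) Suppose first that $L$ is annihilated by an admissible $p$. Then $L$ and $L^\vee$ are quotients of sums of copies of $R/(p)$, and Lemma 4.1 applies. In general, intersect $L$ with a composition series of $L\otimes\mathbf Q$. The successive quotients are lattices of the kind just treated, and Lemma 4.3 applies.

(2) The case $p=t$ is clear. Otherwise $p=a^*$, where $a$ has no zeros in the disc $|t|\leq1/\mu$. Take $q$ from Theorem 3.1(2). In the exact sequence
$$0\to R/(q^*)\to R/((aq)^*)\to R/(p)\to0$$
the first two lattices are tame, by Lemma 3.3. So $p$ is admissible, and $[R/(p)]=0$ by (1) and Lemma 4.3.

(3) The characteristic polynomial $\chi$ of the module maps it into its torsion subgroup. That subgroup is finite, so it is annihilated by $t^i(t^j-1)$ for some $i,j\geq1$. Hence the module is a quotient of a sum of copies of $R/(\chi\,t^i(t^j-1))$. This lattice is admissible by (2). □

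For an admissible module $H$, choose an exact sequence $0\to Q\to P\to H\to0$ with $P$ an admissible lattice, and put
$$[H]=[P]-[Q].$$
This does not depend on the choice. Indeed, given a second choice $P',Q'$, the lattice $P\times_HP'$ is an extension of $P$ by $Q'$, and also of $P'$ by $Q$. For a lattice $H$ the definition agrees with the earlier one.

The class is additive in exact sequences. If $H'\subset H$ has preimage $P_1$ in $P$, then $[H']=[P_1]-[Q]$ and $[H/H']=[P]-[P_1]$.

**Proposition 4.5.** *Let $H$ be admissible, and let $m_p$ be the multiplicity of $p$ in its characteristic polynomial. Then*
$$[H]=\sum_pm_p\,[R/(p)].$$

*Proof.* The module $H$ has a filtration whose quotients are $R$ modulo prime ideals. Each quotient is either $R/(p)$ or $\mathbf F_\ell[t]/(u)$, with $\ell$ a prime and $u$ monic irreducible. Each $R/(p)$ occurs $m_p$ times. So it suffices to show that the finite quotients have class zero.

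For monic $u\in\mathbf F_\ell[t]$ put $w(u)=[\mathbf F_\ell[t]/(u)]$. Then $w(uu')=w(u)+w(u')$. Suppose that $u$ is the reduction of a monic $U\in R$ whose roots have modulus less than $\mu$. Then $w(u)=0$, because of the exact sequence
$$0\to R/(U)\xrightarrow{\ \ell\ }R/(U)\to\mathbf F_\ell[t]/(u)\to0 .$$
In particular $w(t)=0$.

Now let $u(0)\neq0$, and write a monic lift of $u$ as $a^*$. Choose $K$ with $\ell\sum_{k>K}\mu^{-k}<1$, and take $q$ from Theorem 3.1(1). Let $c$ be obtained from $aq$ by reducing its coefficients into $\{0,\dots,\ell-1\}$.

Then $\|c-1\|<1$, so all roots of $c^*$ have modulus less than $\mu$. The same holds for $q^*$. The leading coefficient of $aq$ is prime to $\ell$, so $c^*\equiv a^*q^*\pmod\ell$. It follows that $w(u)=0$. □

### C. Making a pair tame

**Theorem 4.6.** *Let $(C,F)$ be a pair whose homology modules $H_k$ are admissible and satisfy $\sum(-1)^k[H_k]=0$. Then it is equivalent to a pair all of whose lattices are tame.*

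*Proof.* Choose exact sequences $0\to Q_k\to P_k\to H_k\to0$ with admissible lattices $P_k$. The group $H_{n-2}$ is free, so we may take $Q_{n-2}=0$. Put $C'_k=P_k\oplus Q_{k-1}$, with the differential given by the inclusions $Q_k\subset P_k$. This is a complex in the degrees $2,\dots,n-2$.

Free complexes over $\mathbf Z$ are determined by their homology. So there is a homotopy equivalence $C'\to C$ inducing the identity on the groups $H_k$. Use it to transport $F$ to a chain map $F'$ of $C'$.

Let $F^0$ be the action of $t$ on the lattices $P_k$ and $Q_k$. Then $F'-F^0$ is zero on homology, so it maps $P_k$ into $\partial Q_k$. After changing $F'$ by a chain homotopy with components $P_k\to Q_k$, we may assume that $F'-F^0$ vanishes on every $P_k$. Being a chain map, it then sends $Q_{k-1}$ into the cycles $P_k$.

Thus $C'_k$, with $t$ acting as $F'$, is an extension of $Q_{k-1}$ by $P_k$. Hence $C'_k\in\mathcal S$ and
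$$\sum(-1)^k[C'_k]=\sum(-1)^k[H_k]=0.\tag{4.1}$$

For $L\in\mathcal S$, adding a pair $L\xrightarrow{\,1\,}L$ in two adjacent degrees preserves both the equivalence class and (4.1). For $k=2,\dots,n-3$ in turn, add such a pair in degrees $k+1,k$ so that the lattice in degree $k$ becomes tame.

By (4.1), the lattice in degree $n-2$ now has class zero. So it becomes tame after adding some tame $N$. Add $N\xrightarrow{\,1\,}N$ in degrees $n-2,n-3$. □

### D. Proof of the Main Theorem

By Lemma 1.2 we may assume that $f$ is cellular. Its pair $(C,F)$ has the homology modules $H_k=H_k(M)$, $2\leq k\leq n-2$.

We use Lind's theorem [9]: every Perron number is the spectral radius of a primitive nonnegative integer matrix, and the spectral radii $\geq1$ of nonnegative integer matrices are exactly the weak Perron numbers.

#### 1. Proof of (1)

Take $\mu=\kappa$. All eigenvalues of the $H_k$ have modulus less than $\mu$. By Lemma 4.4 and Proposition 4.5, the $H_k$ are admissible and have class zero. Theorem 4.6 gives an equivalent pair with bases in which $\rho(|F'_k|)\leq\kappa$ for all $k$.

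Let $L$ be the lattice defined by a nonnegative integer matrix of spectral radius $\kappa$. Add $L\xrightarrow{\,1\,}L$ in degrees $3,2$. Then $\max_k\rho(|F'_k|)=\kappa$, and Theorem 2.1 applies. □

#### 2. Sufficiency in (2)

Take $\mu=s>1$. Choose $d$ such that $\lambda^d=s^d$ for all $\lambda$ in all the $\Lambda_k$. Every conjugate of $s^d$ is the $d$-th power of an eigenvalue of $f_*$. So $s^d$ is a Perron number.

*The $H_k$ are admissible.* Let $e$ be any exponent for which $s^e$ is Perron, and let $p_e$ be the minimal polynomial of $s^e$. For a nonnegative integer matrix $B$ with $\rho(B)=s^e$ put
$$I_e(B)=R\otimes_{\mathbf Z[t^e]}\mathbf Z^m,\qquad t^e\text{ acting on }\mathbf Z^m\text{ by }B.$$
On this lattice $t$ has a nonnegative matrix with characteristic polynomial $\det(t^e-B)$. So $I_e(B)$ is tame.

By Lemma 5.1, $R/(p_e(t^e))$ is a quotient of such a lattice. Hence every irreducible factor of $p_e(t^e)$ is admissible. An irreducible factor of the characteristic polynomial of $H_k$ either divides $p_d(t^d)$ or has all its roots of modulus less than $s$. In both cases it is admissible.

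*The multiplicities.* For a root of unity $\zeta$, let $m(\zeta)$ be the alternating sum over $k$ of the multiplicities of $s\zeta$ in $\Lambda_k$. The function $m$ is determined by its power sums $r_j$. By (P2) it is therefore Galois invariant. By Möbius inversion, it is a finite integer combination $\sum_en_e\mathbf 1_e$, where $\mathbf 1_e$ is the indicator function of the $e$-th roots of unity. Thus
$$r_j=\sum_{e\mid j}e\,n_e.\tag{4.2}$$

We claim that $n_j=0$ unless $s^j$ is Perron. Suppose that $s^j$ is not Perron. Since $s^d$ is Perron, $s$ has a conjugate $\omega s$, where $\omega$ is a root of unity and $\omega^j\neq1$. Take a Galois automorphism sending $s$ to $\omega s$.

This automorphism permutes the eigenvalues on each $H_k$, and it preserves the set of products of $s$ with roots of unity. By (P1) it permutes each $\Lambda_k$, so it fixes $s^jr_j$. Since $r_j$ is rational, $\omega^jr_j=r_j$, and hence $r_j=0$. Powers of Perron numbers are Perron, so $s^e$ is not Perron for any divisor $e$ of $j$. The claim now follows from (4.2) by induction.

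*The class in $W$.* For each $e$ with $n_e\neq0$, choose a primitive matrix $B_e$ with $\rho(B_e)=s^e$. The lattice $I_e(B_e)$ is tame. Its eigenvalues of modulus $s$ are the roots of $z^e=s^e$, and each is simple. In particular it is admissible.

By Proposition 4.5 and Lemma 4.4(2), the class of an admissible module depends only on the multiplicities of its eigenvalues of modulus $s$. Therefore
$$\sum(-1)^k[H_k]=\sum_en_e\,[I_e(B_e)]=0 .$$
Theorems 4.6 and 2.1 give a Smale diffeomorphism isotopic to $f$ with entropy at most $\log s$. Equality holds by [1]. □

#### 3. Necessity in (2)

Let $g$ be a Smale diffeomorphism isotopic to $f$, with $h(g)=\log s$. Choose a filtration for $g$ with one basic set in each step.

Bowen and Franks [2] associate to the $i$-th basic set an integer matrix $A_i$, where $|A_i|$ is an irreducible transition matrix for that set. On the relative homology of the $i$-th step, $g_*$ is nilpotent except in the degree equal to the unstable dimension. In that degree it has the same nonzero eigenvalues as $A_i$, with multiplicities.

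By the exact sequences of the filtration, every eigenvalue of $f_*$ is an eigenvalue of some $A_i$. Also, $r_j$ is a signed sum of the numbers $\sum(\lambda/s)^j$, each taken over the eigenvalues of modulus $s$ of one $A_i$.

We have $\rho(|A_i|)\leq s$. Suppose that $A_i$ has an eigenvalue $\lambda$ of modulus $s$. By Wielandt's lemma [6, Ch. XIII, §2], $A_i$ is conjugate to $(\lambda/s)|A_i|$. Let $e$ be the period of $|A_i|$. Then the eigenvalues of $A_i$ of modulus $s$ are the roots of $z^e=\lambda^e$, and each is simple.

As $A_i$ is real, this set is invariant under complex conjugation, so $\lambda^e=\pm s^e$. This proves (P1). The corresponding sums $\sum(\lambda/s)^j$ equal $0$ or $\pm e$, which proves (P2). □

## §5. Appendix. Nonnegative matrices over a Perron lattice

**Lemma 5.1.** *Let $\kappa>1$ be a Perron number with minimal polynomial $p$. There are a nonnegative integer matrix $B$ with $\rho(B)=\kappa$ and a surjection $\mathbf Z^m\to\mathbf Z[u]/(p)$ that carries $B$ to multiplication by $u$.*

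*Proof.* Put $L=\mathbf Z[u]/(p)$. Write $L\otimes\mathbf R=\mathbf R\xi\oplus V$, where $u\xi=\kappa\xi$ and $V$ is the invariant complement. Choose a norm on $V$ and a number $\theta\in(0,1)$ with $|ux|\leq\theta\kappa|x|$ for $x\in V$. Put
$$\mathcal C_c=\{y\xi+x:\ |x|\leq cy\}.$$
Then $u\,\mathcal C_1\subset\mathcal C_\theta$, and $\mathcal C_\theta\setminus\{0\}$ lies in the interior of $\mathcal C_1$. So there is a cone $\mathcal P$, spanned by finitely many vectors of $L$, with $\mathcal C_\theta\subset\mathcal P\subset\mathcal C_1$. It satisfies $u\mathcal P\subset\mathcal P$.

By Gordan's lemma, the semigroup $\mathcal P\cap L$ has finitely many nonzero generators $z_1,\dots,z_m$. They generate $L$ as a group, since $\mathcal P$ has interior points. Write $uz_i=\sum_jB_{ji}z_j$ with integers $B_{ji}\geq0$.

The $\xi$-coordinates of the $z_i$ form a strictly positive left eigenvector of $B$ with eigenvalue $\kappa$. Hence $\rho(B)=\kappa$. □
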